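\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\advance\textwidth by 1.2in \advance\oddsidemargin by -.6in
\advance\evensidemargin by -.6in
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\bpi}{{\boldsymbol\pi}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbb A}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Br}{\mathrm{Br}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
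\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Deg}{Deg}

\begin{document}

\title[Symmetries of quantum loop representations]{The symmetries of the category of finite--dimensional representations of twisted and untwisted quantum loop algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{abstract}
The finite--dimensional representations of a quantum loop algebra, twisted or untwisted, are governed by a rigid tensor category $\cF$ whose blocks are indexed by the root lattice of a simply--laced Dynkin diagram $\Delta$. We determine all tensor autoequivalences of $\cF$. The group of permutations which they induce on the simple modules is $\Br\rtimes\Aut\Delta$, where $\Br$ is the Artin braid group of $\Delta$, and those which fix every simple module form an explicit group of formal power series. The braid relations can be made to hold as isomorphisms of tensor functors, as conjectured by Kashiwara, Kim, Oh and Park. We deduce which blocks are conjugate, and we classify the complete duality data and the root modules of $\cF$.

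\section*{Introduction}

Let $L^\sigma(\mathfrak g)$ be the twisted loop algebra attached to a diagram automorphism $\sigma$ of a simple Lie algebra $\mathfrak g$. Senesi \cite{S}, extending work of Chari and Moura \cite{CM1}, labelled the blocks of its finite--dimensional representations by twisted spectral characters. The values of these characters lie in a finite group, the weight lattice of $\mathfrak g$ modulo the root lattice.

After quantization there are many more blocks \cite{EM,CM2}. Up to shifts of the spectral parameter, it is enough to consider the subcategory $\cF$ introduced by Hernandez and Leclerc \cite{HL}. Kashiwara, Kim, Oh and Park \cite{KKOP2} showed that the blocks of $\cF$ are labelled by the whole root lattice $Q$ of a simply--laced diagram $\Delta$. For the quantization of $L^\sigma(\mathfrak g)$ this is the diagram of $\mathfrak g$. The set of labels now carries an action of a Weyl group. One would like to know whether this action comes from the category, and more generally what the symmetries of the category are.

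The evidence so far points to the braid group $\Br$ of $\Delta$. It acts on the quantum Grothendieck ring \cite{KKOP4,JLO}, faithfully by \cite{KKOP5}, and on the crystal which labels the simple modules \cite{Pa}. In type $A$ the action was lifted to functors on a graded substitute for $\cF$ in \cite{KKOP4}. There it is conjectured that $\cF$ itself has tensor autoequivalences satisfying the braid relations (see \cite{Pa} for a statement in all types). I know of no earlier result which bounds the group of autoequivalences from above.

The main result of this paper, Theorem \ref{main}, computes this group in every affine type. There is an exact sequence
\[1\longrightarrow\Theta\rtimes\Aut\bk[[x]]\longrightarrow\Aut^\otimes\cF\longrightarrow\Br\rtimes\Aut\Delta\longrightarrow1,\]
where $\Theta$ is an explicit abelian group of power series, and the sequence splits over $\Br$. The splitting proves the conjecture, and the exactness shows that there are no further symmetries. Here $\Aut^\otimes\cF$ is a group of isomorphism classes of functors. We do not study the coherence of the isomorphisms in the braid relations.

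The upper bound comes from an intrinsic description of the braid group. Consider the bounded tensor Serre subcategories of $\cF$ which are closed under left duals. We show that, ordered by inclusion, they form a copy of $\Br$ with its prefix order. The same result shows that every complete duality datum in the sense of \cite{KKOP3} comes from a standard one by reflections and relabelling, and that the root modules form one orbit of $\Br$. These statements are modelled on results about $t$--structures and spherical objects in $2$--Calabi--Yau categories \cite{BT,BDL,HW}. To construct the functors we start from the Schur--Weyl equivalence of \cite{KKK,F,Nao} and adjoin duals, using a construction of Tambara and of Pastro and Street \cite{T,PS}.

Section 1 collects the facts we need on quantum loop algebras, and computes extensions between Weyl modules and their duals. Section 2 recalls the Schur--Weyl equivalence and finds the automorphisms of its source. Section 3 states the main theorem, reduces it to three propositions, proves them in turn, and draws the consequences.

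\section{The quantum loop algebras and the modules $W(\bpi)$}

\subsection{Preliminaries}
Let $\bk$ be the algebraic closure of $\mathbb C(q)$. Let $U$ be the quantum affine algebra over $\bk$, without degree operator, of an arbitrary affine type. Our conventions are those of \cite{KKOP3}. Write $P_0^+$ for the set of dominant classical weights of level zero, $\le$ for the dominance order, and $W_0$ for the finite Weyl group. All $U$--modules are integrable weight modules, and all functors are $\bk$--linear.

Join two fundamental modules by an edge if their tensor product is reducible, and fix a connected component of this graph. For a collection $\mathsf X$ of modules, let $\langle\mathsf X\rangle$ be the smallest full subcategory which contains $\mathsf X$ and the trivial module $\one$, and is closed under tensor products, subquotients and extensions. Then $\cF$ is the subcategory generated in this way by the chosen component. Every finite--dimensional simple $U$--module is a tensor product of spectral shifts of simple objects of $\cF$.

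The category $\cF$ is rigid and its Grothendieck ring is commutative. We write $M^*=DM$ for the right dual, with evaluation $\ev_M:M\otimes M^*\to\one$, so that
\begin{equation}\label{adj}
\Hom(M\otimes X,Y)=\Hom(X,M^*\otimes Y),\qquad\Hom(X\otimes M^*,Y)=\Hom(X,Y\otimes M).
\end{equation}
Two simple modules \emph{commute} if their tensor product is simple. A simple module is \emph{real} if it commutes with itself.

If $U$ has type $X_N^{(r)}$ with $X\in\{A,D,E\}$, let $\Delta=X_N$. In types $B_n^{(1)},C_n^{(1)},F_4^{(1)},G_2^{(1)}$ let $\Delta=A_{2n-1},D_{n+1},E_6,D_4$ respectively. Let $I$ be the set of vertices of $\Delta$, and write $i\sim j$ for adjacent vertices. Let $Q$ be the root lattice, with simple roots $\alpha_i$, simple reflections $s_i$, and form normalized by $(\alpha_i,\alpha_i)=2$. Let $\mathcal W$ be the Weyl group and $\ell$ the number of positive roots.

\begin{prop}[\cite{KKOP2}]\label{blocks}
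The block decomposition of $\cF$ is $\cF=\bigoplus_{\beta\in Q}\cF_\beta$, and $\cF_\beta\otimes\cF_\gamma\subseteq\cF_{\beta+\gamma}$.
\end{prop}

We write $\wt M=\beta$ for $M\in\cF_\beta$. A tensor autoequivalence $\Phi$ permutes the blocks, and so induces an automorphism $w_\Phi$ of the group $Q$.

\subsection{$R$--matrices and duality data}
Let $M_z$ be the spectral shift of $M$, on which $e_0,f_0$ act by $ze_0,z^{-1}f_0$. The universal $R$--matrix is an isomorphism $R_{M,N}:M\otimes N_z\to N_z\otimes M$ over $\bk((z))$. It is natural in $M$ and $N$, and it is \emph{multiplicative}:
\[R_{M\otimes M',N}=(R_{M,N}\otimes1)(1\otimes R_{M',N}),\qquad R_{M,N\otimes N'}=(1\otimes R_{M,N'})(R_{M,N}\otimes1).\]
For simple $M,N$ the intertwiners $M\otimes N_z\to N_z\otimes M$ over $\bk(z)$ form a line. It is spanned by the map $R^{\rm norm}_{M,N}$ which exchanges the highest weight vectors, and $R^{\rm norm}_{N,M}(z^{-1})R^{\rm norm}_{M,N}(z)=1$.

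In \cite{KKOP1} one finds a group $\bk(z)^\times\subset\mathcal G\subset\bk((z))^\times$ such that $R^{\rm norm}_{M,N}\in\mathcal G\,R_{M,N}$, and a homomorphism $\Deg:\mathcal G\to\mathbb Z$. On $\bk(z)^\times$ it is twice the order of vanishing at $z=1$. One sets $\Lambda(M,N)=\Deg c$, where $cR_{M,N}$ is rational, and is regular and nonzero at $z=1$. Finally $\fd(M,N)=\frac12(\Lambda(M,N)+\Lambda(N,M))$.

\begin{prop}[\cite{KKOP1,KKOP2}]\label{dfacts}
Let $L,M,N$ be simple, with $L$ real.
\begin{enumerate}
\item[(i)] $\fd(M,N)$ is the sum of the orders of the poles of $R^{\rm norm}_{M,N}$ and $R^{\rm norm}_{N,M}$ at $z=1$.
\item[(ii)] $(\wt M,\wt N)=-\sum_{k\in\mathbb Z}(-1)^k\fd(M,D^kN)$.
\item[(iii)] $L$ commutes with $M$ if and only if $\fd(L,M)=0$. If $\fd(L,M)=1$, then $L\otimes M$ has length two.
\item[(iv)] If $L$ commutes with $M$ and $N$, it commutes with every simple constituent of $M\otimes N$.
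\end{enumerate}
\end{prop}

\begin{defn}[\cite{KKOP3}]
A \emph{root module} is a real simple module $L$ such that $\fd(L,D^kL)$ is $1$ for $k=\pm1$ and $0$ otherwise. A \emph{complete duality datum} is a family $(L_i)_{i\in I}$ of root modules with the following properties.
\begin{enumerate}
\item[(i)] For $i\ne j$, the number $\fd(L_i,D^kL_j)$ is $1$ if $k=0$ and $i\sim j$, and is $0$ otherwise.
\item[(ii)] Every simple object of $\cF$ is the head of a finite product $\cdots\otimes DM_1\otimes M_0\otimes D^{-1}M_{-1}\otimes\cdots$, with each $M_k$ simple in $\langle L_i:i\in I\rangle$.
\end{enumerate}
\end{defn}

Other index sets are allowed in \cite{KKOP3}, but it is shown there that only the type $\Delta$ occurs. It is also shown there that $\Lambda(L_i,L_j)=\fd(L_i,L_j)$, and that the \emph{reflections}
\[\cS_i(L_j)=\begin{cases}L_i^*,&j=i,\\ \hd(L_i\otimes L_j),&j\sim i,\\ L_j,&\text{otherwise},\end{cases}\]
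are bijections of the set of complete duality data.

\subsection{The monoid $\mathcal P$ and the modules $W(\bpi)$, $V(\bpi)$}
Fix a Q--datum for $U$ and a reduced expression $s_{i_1}\cdots s_{i_\ell}$ of the longest element of $\mathcal W$ which is adapted to it \cite{FO,KKOP3}. We use this choice only through Propositions \ref{pbw} and \ref{sw}. It gives an enumeration $(S_k)_{k\in\mathbb Z}$ of the fundamental modules in $\cF$, with $S_k^*\cong S_{k+\ell}$.

Let $\mathcal P$ be the free commutative monoid on the $S_k$. This is the monoid of Drinfeld polynomials of the simple objects of $\cF$. For $\bpi\in\mathcal P$, let $W(\bpi)$ be the tensor product of the factors of $\bpi$ in decreasing order of their indices, and let $W^\vee(\bpi)$ be the product in increasing order. Let $\lambda_\bpi$ be their highest weight and $V(\bpi)$ the constituent in which this weight occurs. The dual of $W(\bpi)$ is $W^\vee(\bpi^*)$, where $\bpi^*$ is obtained by adding $\ell$ to all indices.

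For an interval $J\subseteq\mathbb Z$, let $\mathcal P_J$ be generated by the $S_k$ with $k\in J$. Let $\cF_J$ consist of the modules all of whose constituents are of the form $V(\bpi)$ with $\bpi\in\mathcal P_J$.

\begin{prop}[{\cite[Sections 4--6]{KKOP3}, \cite{Kas}}]\label{pbw}\mbox{}
\begin{enumerate}
\item[(i)] $V(\bpi)$ is the head of $W(\bpi)$ and the socle of $W^\vee(\bpi)$.
\item[(ii)] If $\bpi\in\mathcal P_J$ then $W(\bpi)\in\cF_J$. Hence $\cF_J=\langle S_k:k\in J\rangle$.
\item[(iii)] $S_k$ and $S_l$ commute if $k>0$ and $l\le-\ell$.
\end{enumerate}
\end{prop}

Suppose that no index occurring in $\bpi$ is smaller than an index occurring in $\bpi'$. Then (i) gives
\begin{equation}\label{order}
V(\bpi\bpi')\cong\hd\bigl(V(\bpi)\otimes V(\bpi')\bigr)\cong\operatorname{soc}\bigl(V(\bpi')\otimes V(\bpi)\bigr),
\end{equation}
and this constituent occurs once.

\begin{lem}\label{commutant}
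A simple module lies in $\cF_{>0}$ if and only if it commutes with all simple objects of $\cF_{\le-\ell}$.
\end{lem}
\begin{proof}
Let $\bpi\in\mathcal P_{>0}$ and $\bpi'\in\mathcal P_{\le-\ell}$. By Proposition \ref{pbw}(iii), $V(\bpi')\otimes V(\bpi)$ is a quotient of $W(\bpi\bpi')$. It is also a submodule of $W^\vee(\bpi\bpi')$, so it is simple.

Conversely, suppose that the smallest index in $\bpi$ is $k\le0$. Then $V(\bpi)\subseteq S_{k-\ell}^*\otimes W^\vee(\bpi/S_k)$. By \eqref{adj} there is a nonzero map $S_{k-\ell}\otimes V(\bpi)\to W^\vee(\bpi/S_k)$. It kills the highest weight space, so its source is not simple.
\end{proof}

\subsection{Extensions}
The arguments of this subsection are the usual ones for highest weight categories; compare \cite{F,Nao}. Call a finite set $\Sigma\subset P_0^+$ \emph{saturated} if it is closed downwards. Let $U_\Sigma$ be the quotient of $U$ whose modules are the weight modules with weights in $W_0\Sigma$.

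\begin{prop}[\cite{Kas,BN,Nak}]\label{BN}
Let $\lambda$ be maximal in a saturated set $\Sigma$, and let $e\in U_\Sigma$ be the projector onto the weight $\lambda$. Then $U_\Sigma e$ is the extremal weight module of weight $\lambda$. In particular, this module and $\bA_\lambda=eU_\Sigma e$ do not depend on $\Sigma$. The ring $\bA_\lambda$ is a finitely generated commutative domain. The $\bA_\lambda$--module $U_\Sigma e$ is free, and its rank is the dimension of any tensor product of fundamental modules with highest weight $\lambda$.
\end{prop}

The same holds for $eU_\Sigma$, by the anti--automorphism which exchanges $e_i$ and $f_i$. Thus the exact functor $N\mapsto eN$ has exact adjoints $U_\Sigma e\otimes_{\bA_\lambda}-$ and $\nabla_\lambda=\Hom_{\bA_\lambda}(eU_\Sigma,-)$. For $\lambda_\bpi=\lambda$, put $\bk_\bpi=eV(\bpi)$. These one--dimensional $\bA_\lambda$--modules are pairwise non--isomorphic. Proposition \ref{pbw}(i) and a comparison of dimensions give
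\[W(\bpi)\cong U_\Sigma e\otimes_{\bA_\lambda}\bk_\bpi,\qquad W^\vee(\bpi)\cong\nabla_\lambda(\bk_\bpi).\]

\begin{lem}\label{E}
The group $E^n(X,Y)=\Ext^n_{U_\Sigma}(X,Y)$ is the same for all saturated $\Sigma$ for which it is defined. The group $E^n(W(\bpi),\nabla_\lambda(M))$ equals $\Ext^n_{\bA_\lambda}(\bk_\bpi,M)$ if $\lambda_\bpi=\lambda$, and is zero otherwise.
\end{lem}
\begin{proof}
Let $\lambda$ be maximal in $\Sigma$ and put $\Sigma'=\Sigma\setminus\{\lambda\}$. The kernel of $U_\Sigma\to U_{\Sigma'}$ is $\mathfrak j=U_\Sigma eU_\Sigma$. The natural map $g:eU_\Sigma\to\Hom_{\bA_\lambda}(U_\Sigma e,\bA_\lambda)$ is a map between free modules of the same rank. A generic tensor product of fundamental modules is simple, and $g$ is invertible modulo the corresponding maximal ideal. So $g$ is injective.

The multiplication $U_\Sigma e\otimes_{\bA_\lambda}eU_\Sigma\to\mathfrak j$, followed by the action on $U_\Sigma e$, is $1\otimes g$. Hence the multiplication is bijective, and $\mathfrak j$ is a direct sum of copies of the projective module $U_\Sigma e$. It follows that $\Ext^{>0}_{U_\Sigma}(U_{\Sigma'},Y)=0$ for every $U_{\Sigma'}$--module $Y$. This proves the first statement.

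For the second, take the smallest $\Sigma$ which contains $\lambda$ and $\lambda_\bpi$. One of these two weights is maximal in $\Sigma$, and we use the corresponding adjunction.
\end{proof}

\begin{prop}\label{ext}
For every interval $J$ and all $X,Y\in\cF_J$ we have $\Ext^n_{\cF_J}(X,Y)=E^n(X,Y)$. In particular, $\Ext^n_{\cF_J}(W(\bpi),W^\vee(\bpi'))=0$ for all $n$ if $\bpi\ne\bpi'$.
\end{prop}
\begin{proof}
Fix a saturated set $\Sigma=\{\lambda_1,\dots,\lambda_r\}$, numbered so that each $\Sigma_j=\{\lambda_1,\dots,\lambda_j\}$ is saturated. Let $\Pi=\{\bpi\in\mathcal P_J:\lambda_\bpi\in\Sigma\}$, and let $\mathcal M$ be the category of locally finite modules with constituents $V(\bpi)$, $\bpi\in\Pi$. We claim that if $N\in\mathcal M$ satisfies $E^1(W(\bpi),N)=0$ for all $\bpi\in\Pi$, then $E^n(W(\bpi),N)=0$ for all $\bpi\in\Pi$ and $n\ge1$.

Let $N_j$ be the largest submodule of $N$ with weights in $W_0\Sigma_j$. We assume $N_{j-1}=0$ and use descending induction on $j$. Put $\lambda=\lambda_j$, and let $M$ be the $\lambda$--weight space of $N_j$. The kernel and cokernel of $N_j\to\nabla_\lambda(M)$ have weights in $W_0\Sigma_{j-1}$, so the kernel is zero. The cokernel $C$ lies in $\mathcal M$ by Proposition \ref{pbw}(ii).

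If $\bpi\in\Pi$ and $\lambda_\bpi\in\Sigma_j$, then $\Hom(W(\bpi),N/N_j)=0$, and hence $E^1(W(\bpi),N_j)=0$. For $\lambda_\bpi\in\Sigma_{j-1}$ this gives $\Hom(W(\bpi),C)=0$ by Lemma \ref{E}. Thus $C=0$. For $\lambda_\bpi=\lambda$ it then gives $\Ext^1_{\bA_\lambda}(\bk_\bpi,M)=0$. As $M$ is locally finite with constituents among these $\bk_\bpi$, it is an injective $\bA_\lambda$--module. By Lemma \ref{E}, $E^{>0}(W(\bpi),N_j)=0$ for all $\bpi\in\Pi$. The claim follows from the inductive hypothesis for $N/N_j$.

Now let $N$ be injective in $\mathcal M$. Since $U$ is finitely generated, an extension of a finite--dimensional module by a locally finite one is locally finite. So $E^1(X,N)=0$ for every finite--dimensional $X\in\mathcal M$. Using the claim and the surjections $W(\bpi)\to V(\bpi)$, we get $E^n(X,N)=0$ for all $n\ge1$ by induction on $n$. Therefore $E^n$ is computed by injective resolutions in $\mathcal M$. These also compute Ext in the subcategory of finite--dimensional objects. The result follows on taking the union over $\Sigma$.
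\end{proof}

\section{The quiver Hecke algebras and the category $\cH$}

\subsection{The category $\cR$}
Orient $\Delta$, and let $d_{ij}$ be the number of arrows from $i$ to $j$. Let $\beta$ be a sum of $n$ simple roots, and let $\nu$ run over the words in $I$ of weight $\beta$. Form the skew group algebra
\[\Bigl(\bigoplus_\nu\operatorname{Frac}\bk[[x_1,\dots,x_n]]\,e(\nu)\Bigr)\rtimes\mathfrak S_n,\]
and write $t_a$ for the transposition $(a,a+1)$. The completed quiver Hecke algebra $R(\beta)$ \cite{KL,KKK} is the subalgebra generated by the $\bk[[x_1,\dots,x_n]]e(\nu)$ and the elements
\[\tau_ae(\nu)=\begin{cases}(x_a-x_{a+1})^{-1}(t_a-1)e(\nu),&\nu_a=\nu_{a+1},\\ t_a(x_a-x_{a+1})^{d_{\nu_a\nu_{a+1}}}e(\nu),&\nu_a\ne\nu_{a+1}.\end{cases}\]
The skew group algebra is recovered by inverting the nonzero central elements. The finite--dimensional modules over all the $R(\beta)$ form a tensor category $\cR$, under induction along concatenation of words.

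Reversing an arrow changes the defining relations only by a sign, which is absorbed by rescaling the $\tau_ae(\nu)$. So $\cR$ does not depend on the orientation, and every automorphism of $\Delta$ is induced by a tensor autoequivalence of $\cR$ which preserves the variables $x_a$. Let $L(i)$ be the simple $R(\alpha_i)$--module. Every simple object other than $\one$ is the head of a product of some $L(i)$ with a simple object, and occurs in that product once \cite{KL}.

\subsection{The Schur--Weyl equivalence}
For $M\in\cF$, let $\widehat M=M[[x]]$ be the spectral shift with $z=1+x$. Put $\cH^m=\cF_{(m,m+\ell]}$.

\begin{prop}[\cite{KKK,Nao,KKOP3}]\label{sw}
For $0\le m\le\ell$ there are a complete duality datum $\cD^m=(L_i^m)_{i\in I}$ and a tensor equivalence $F_m:\cR\to\cH^m$, which takes the $R(\alpha_i)$--module $\bk[[x]]/x^n$ to $\widehat{L_i^m}/x^n$, compatibly with $x$ and $n$. For $m<\ell$ and $i=i_{m+1}$ we have $L_i^m=S_{m+1}$ and $\cD^{m+1}=\cS_i\cD^m$.
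\end{prop}

Here $\cD^m$ is the datum of the Q--datum obtained by reflecting at $i_1,\dots,i_m$. The functor is that of \cite{KKK}, and it is an equivalence by \cite{Nao}. We write $\cH=\cH^0$ and $L_i=L_i^0$, and we label the blocks so that $\wt L_i=\alpha_i$.

\begin{lem}\label{gen}
Every simple object of $\cF$ is obtained from $\one$ and the $L_i$ by repeating two operations: applying $D^{\pm1}$, and passing from $M,N$ to the head of $M\otimes N$ when this head is simple and occurs once. In particular, a tensor autoequivalence which fixes every $L_i$ fixes every simple module.
\end{lem}
\begin{proof}
For objects of $\cH$ this is the property of $\cR$ recalled above. The general case follows from \eqref{order}.
\end{proof}

\subsection{The group $\Theta$}
\begin{defn}
Let $\Theta$ be the group of families $(\theta_{ij})_{i,j\in I}$ of units of $\bk[[u,v]]$ such that
\[\theta_{ij}(u,v)\,\theta_{ji}(v,u)=1,\qquad\theta_{ii}(u,u)=1.\]
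The group $\Aut\bk[[x]]$ of formal changes of coordinate acts on $\Theta$ by substitution in both variables.
\end{defn}

\begin{lem}\label{kernel}
The isomorphism classes of tensor autoequivalences of $\cR$ which fix every $L(i)$ form the group $\Theta\rtimes\Aut\bk[[x]]$.
\end{lem}
\begin{proof}
By passing to inverse limits, such a functor acts on finitely generated modules. It fixes each $R(\alpha_i)$ up to an isomorphism, which we choose. The projective module $R(\beta)e(\nu)$ is the product of the $R(\alpha_{\nu_a})$, so it is fixed too. We obtain automorphisms $\psi$ of all the algebras $R(\beta)$, which fix the $e(\nu)$ and are compatible with concatenation. Conversely, such a family defines a tensor autoequivalence and determines it up to isomorphism. A different choice of isomorphisms conjugates $\psi$ by an element $\sum_\nu\prod_ag_{\nu_a}(x_a)e(\nu)$, which is central. So we must classify the families $\psi$.

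We have $\psi(x_ae(\nu))=\varphi_{\nu_a}(x_a)e(\nu)$ for some $\varphi_i\in\Aut\bk[[x]]$. Extend $\psi$ to the skew group algebras. Commutation with $x_1,x_2$ shows that
\[\psi(t_1e(i,j))=t_1\theta_{ij}(x_1,x_2)e(i,j),\qquad\theta_{ij}\in\operatorname{Frac}\bk[[u,v]].\]
The relation $t_1^2=1$ gives $\theta_{ij}(u,v)\theta_{ji}(v,u)=1$. These data determine $\psi$.

Let $i\ne j$. The space $e(j,i)R(\alpha_i+\alpha_j)e(i,j)=\tau_1\bk[[x_1,x_2]]e(i,j)$ is preserved by $\psi$. Hence $\theta_{ij}\cdot(\varphi_i(u)-\varphi_j(v))^{d_{ij}}/(u-v)^{d_{ij}}$ is a unit. One of $d_{ij},d_{ji}$ is zero, so $\theta_{ij}$ and $\theta_{ji}$ are units. It follows that $\varphi_i=\varphi_j$ for $i\sim j$, so all the $\varphi_i$ are equal. For $i=j$, the operators $\psi(t_1)$ and $\psi(\tau_1)$ preserve $\bk[[x_1,x_2]]$. Applying them to $1$ shows that $\theta_{ii}$ is a unit and $\theta_{ii}(u,u)=1$.

Conversely, for $\varphi\in\Aut\bk[[x]]$ and $\theta\in\Theta$, the formulas define automorphisms of the skew group algebras. These automorphisms and their inverses take the generators of $R(\beta)$ into $R(\beta)$.
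\end{proof}

\section{The symmetries of the category $\cF$}

\subsection{The group $\Aut^\otimes\cF$}
Let $\Aut^\otimes\cF$ be the group of tensor autoequivalences of $\cF$, up to isomorphism of tensor functors. Let $\Aut_0\cF$ be the subgroup which fixes the class of every simple module. The quotient $G$ acts on the simple modules and on the Serre subcategories, and it commutes with $D$.

Let $\Br$ be the Artin braid group of $\Delta$, with generators $\sigma_i$ and positive monoid $\Br^+$. Write $a\preceq b$ if $a^{-1}b\in\Br^+$, and put $\delta=\sigma_{i_1}\cdots\sigma_{i_\ell}$. Intervals for $\preceq$ are finite, and $\delta^Nb\in\Br^+$ for every $b$ and large $N$.

\begin{defn}
Put $\cX_0=\cF_{\le0}=\langle D^kL_i:k<0,\ i\in I\rangle$. A \emph{cut} is a subcategory $\cX=\langle\cX\rangle$ of $\cF$ such that $D^{-1}\cX\subseteq\cX$ and $D^{-N}\cX_0\subseteq\cX\subseteq D^N\cX_0$ for some $N$.
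\end{defn}

The group $G$ acts on the set of cuts. Indeed, for $g\in G$ the finitely many modules $g^{\pm1}L_i$ lie in some $D^N\cX_0$, and then $D^{-N}\cX_0\subseteq g\cX_0\subseteq D^N\cX_0$.

\begin{thm}\label{main}
Let $U$ be of any affine type.
\begin{enumerate}
\item[(i)] There is an isomorphism $\Br\rtimes\Aut\Delta\to G$ under which $\sigma_iL_j=\cS_i(L_j)$, and $pL_j=L_{p(j)}$ for $p\in\Aut\Delta$.
\item[(ii)] $\Aut_0\cF\cong\Theta\rtimes\Aut\bk[[x]]$.
\item[(iii)] The $\sigma_i$ lift to tensor autoequivalences $T_i$ such that $T_iT_jT_i\cong T_jT_iT_j$ for $i\sim j$, and $T_iT_j\cong T_jT_i$ otherwise, as tensor functors.
\item[(iv)] The map $b\mapsto b\cX_0$ is an isomorphism from $(\Br,\preceq)$ onto the set of cuts, ordered by inclusion.
\end{enumerate}
\end{thm}

We divide the proof into three propositions.

\begin{prop}\label{extend}
Every tensor equivalence $\cH\to\cH^m$ extends to a tensor autoequivalence of $\cF$, uniquely up to isomorphism.
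\end{prop}

\begin{prop}\label{cuts}
The formulas in {\rm(i)} define an isomorphism $\Br\rtimes\Aut\Delta\to G$. Every cut has the form $b\cX_0$, and $a\cX_0\subseteq b\cX_0$ if and only if $a\preceq b$.
\end{prop}

\begin{prop}\label{split}
The homomorphism $\Br\to G$ lifts to $\Aut^\otimes\cF$.
\end{prop}

Part (ii) of the theorem follows from Proposition \ref{extend} and Lemmas \ref{gen} and \ref{kernel}. Parts (i) and (iv) are Proposition \ref{cuts}, and (iii) is Proposition \ref{split}.

\subsection{Proof of Proposition \ref{extend}}
We adjoin duals one step at a time. Fix $m$ and $n\ge1$, and put
\[\cA=\cF_{(m,m+n\ell]},\qquad\cB=\cF_{(m,m+(n+1)\ell]}.\]
The letters $A,B,Z$ denote objects of $\cA$. Note that $B^*\in\cB$. We suppress associativity constraints.

\begin{lem}\label{abc}\mbox{}
\begin{enumerate}
\item[(i)] The functor $D^b(\cA)\to D^b(\cB)$ is fully faithful.
\item[(ii)] The objects $A\otimes B^*$ generate the triangulated category $D^b(\cB)$, and each simple object of $\cB$ embeds in one of them.
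\item[(iii)] Each $X\in D^b(\cB)$ lies in a triangle $N\to X\to K\to N[1]$, where $N\in D^b(\cA)$ and $\Hom(M,A\otimes K)=0$ for all $M\in D^b(\cA)$ and $A\in\cA$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from Proposition \ref{ext}. By induction on highest weights, $D^b(\cF_J)$ is generated by the $W(\bpi)$ with $\bpi\in\mathcal P_J$, and also by the $W^\vee(\bpi)$. For $V(\bpi)\in\cB$ write $\bpi=\bpi_1\bpi_2$, where $\bpi_2$ collects the factors of index greater than $m+n\ell$. Then $W^\vee(\bpi)=W^\vee(\bpi_1)\otimes W^\vee(\bpi_2)$ has the form $A\otimes B^*$. This gives (ii).

Let $\mathcal K$ be the triangulated subcategory generated by the $W^\vee(\bpi)$ with $\bpi_2\ne1$. Together with $D^b(\cA)$ it generates $D^b(\cB)$, and $\Hom(D^b(\cA),\mathcal K)=0$ by Proposition \ref{ext}. So every $X$ lies in a triangle with $N\in D^b(\cA)$ and $K\in\mathcal K$. Finally, $\mathcal K$ is also generated by the objects $A\otimes W^\vee(\bpi_2)$ with $\bpi_2\ne1$, so $A\otimes\mathcal K\subseteq\mathcal K$.
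\end{proof}

We now rebuild $D^b(\cB)$ from $\cA$ alone. Let $\cO$ be the following category, which is the one--sided double of \cite{T,PS}. Its objects are the pairs $(A,B)$. The morphisms $(A,B)\to(A',B')$ are spanned by symbols $[f,g]$, bilinear in $f:A\to A'\otimes Z$ and $g:B'\otimes Z\to B$. They are subject to the relations $[(1\otimes h)f,g]=[f,g(1\otimes h)]$ for $h:Z\to Z'$. Composition is
\[[f',g']\circ[f,g]=[(f'\otimes1)f,\ g(g'\otimes1)].\]
There is a functor $\iota:\cO\to\cB$ with
\[\iota(A,B)=A\otimes B^*,\qquad\iota[f,g]=(1\otimes g^\flat)(f\otimes1),\]
where $g^\flat:Z\otimes B^*\to B'^*$ is defined by $\ev_{B'}(1\otimes g^\flat)=\ev_B(g\otimes1)$.

Let $\{B',B\}$ be the largest submodule of $B'^*\otimes B$ which lies in $\cA$. It represents the functor $Z\mapsto\Hom(B'\otimes Z,B)$ on $\cA$. By the Yoneda lemma,
\begin{equation}\label{optic}
\Hom_\cO((A,B),(A',B'))=\Hom_\cA(A,A'\otimes\{B',B\}).
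\end{equation}
Let $K(\cO)$ be the homotopy category of bounded complexes of finite formal sums of objects of $\cO$. The pair $(A,B)$ is covariant in $A$ and contravariant in $B$. So two bounded complexes $P,C$ over $\cA$ give a total complex $(P,C)\in K(\cO)$. Let $\mathcal N$ be the thick subcategory generated by the $(P,C)$ with $P$ or $C$ acyclic. The quotient $K(\cO)/\mathcal N$ depends only on the tensor category $\cA$.

\begin{lem}\label{loc}
The functor $\iota$ induces an equivalence $K(\cO)/\mathcal N\to D^b(\cB)$.
\end{lem}
\begin{proof}
The functor is defined because tensor products and duals are exact. By Lemma \ref{abc}(ii) it suffices to prove that it is bijective on morphisms out of an object $X=(A,B)$. Put
\[h(Y)=\varinjlim\Hom_{K(\cO)}((P,C),Y),\]
where the filtered limit runs over quasi--isomorphisms $P\to A$ and $B\to C$ in $K^b(\cA)$. This is a cohomological functor, and there are natural maps
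\[h(Y)\longrightarrow\Hom_{K(\cO)/\mathcal N}(X,Y)\longrightarrow\Hom_{D^b(\cB)}(\iota X,\iota Y).\]
We claim that the composite is bijective. We may assume that $Y=(A',B')[r]$. By \eqref{optic} and \eqref{adj}, the composite is then the natural map
\begin{equation}\label{comp}
\varinjlim_C\Hom_{D^b(\cA)}(A,A'\otimes\{B',C\}[r])\longrightarrow\Hom_{D^b(\cB)}(A,A'\otimes B'^*\otimes B[r]).
\end{equation}
Take the triangle $N\to B'^*\otimes B\to K$ of Lemma \ref{abc}(iii). The maps $\{B',C\}\to B'^*\otimes C\cong B'^*\otimes B$ factor uniquely through $N$. For $M\in D^b(\cA)$, with $M'\to M$ running over quasi--isomorphisms, we have
\begin{align*}
\varinjlim_C\Hom_{D^b(\cA)}(M,\{B',C\})&=\varinjlim_{C,M'}\Hom_{K^b(\cA)}(B'\otimes M',C)=\Hom_{D^b(\cA)}(B'\otimes M,B)\\
&=\Hom_{D^b(\cB)}(M,B'^*\otimes B)=\Hom_{D^b(\cA)}(M,N).
\end{align*}
Thus the ind--object $(\{B',C\})_C$ of $D^b(\cA)$ is isomorphic to $N$. Every functor preserves such an isomorphism, so the source of \eqref{comp} is $\Hom(A,A'\otimes N[r])$. This is also the target, by the vanishing in Lemma \ref{abc}(iii). The claim is proved.

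It follows that $h$ vanishes on $\mathcal N$, and so is a functor on the quotient category. The identity of $X$ comes from $h(X)$. By naturality, $h(Y)\to\Hom_{K(\cO)/\mathcal N}(X,Y)$ is surjective for every $Y$. Hence both maps are bijective.
\end{proof}

\begin{cor}\label{nat}
Let $H_1,H_2:\cB\to\cF$ be exact functors. Every natural isomorphism $H_1\iota\to H_2\iota$ comes from a unique natural isomorphism $H_1\to H_2$.
\end{cor}
\begin{proof}
Extend the isomorphism termwise to $K(\cO)$. Natural transformations descend uniquely through a localization. So we get an isomorphism of the induced functors $D^b(\cB)\to D^b(\cF)$, which we restrict to $\cB$. Any isomorphism $H_1\to H_2$ extends termwise to $D^b(\cB)$, and uniqueness follows.
\end{proof}

Let $\cA'\subset\cB'$ be a second pair of the same kind.

\begin{lem}\label{step}
A tensor equivalence $\cA\to\cA'$ extends to a tensor equivalence $\cB\to\cB'$. A tensor isomorphism between the restrictions to $\cA$ of two tensor equivalences $\cB\to\cB'$ extends to $\cB$.
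\end{lem}
\begin{proof}
Write the given equivalence as $A\mapsto\bar A$, and suppress its tensor structure. Lemma \ref{loc} gives a triangulated equivalence $\Phi:D^b(\cB)\to D^b(\cB')$, with isomorphisms $\epsilon_{A,B}:\Phi(A\otimes B^*)\to\bar A\otimes\bar B^*$ which are natural on $\cO$. By Lemma \ref{abc}(ii), a complex $X$ has no cohomology in positive degrees if and only if $\Hom(X,A\otimes B^*[r])=0$ for all $A,B$ and all $r<0$. So $\Phi$ preserves the standard $t$--structures, and restricts to an equivalence $\cB\to\cB'$. We give it a tensor structure in three steps.

\emph{Step 1.} Fix $A$. The isomorphisms $(1\otimes\epsilon_{A',B'})^{-1}\epsilon_{A\otimes A',B'}$ are natural in $(A',B')\in\cO$. By Corollary \ref{nat} they extend to isomorphisms
\[l_{A,Y}:\Phi(A\otimes Y)\to\bar A\otimes\Phi Y,\qquad Y\in\cB.\]
By uniqueness, $l$ is natural in $A$, $l_{\one,Y}=1$, and $l_{A\otimes A',Y}=(1\otimes l_{A',Y})l_{A,A'\otimes Y}$. The functor $B^*\otimes-$ is right adjoint to $B\otimes-$, and $\Phi$ is an equivalence. So there are unique isomorphisms $r_{B,Y}:\Phi(B^*\otimes Y)\to\bar B^*\otimes\Phi Y$ with
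\begin{equation}\label{mate}
(\ev_{\bar B}\otimes1)(1\otimes r_{B,Y})\,l_{B,B^*\otimes Y}=\Phi(\ev_B\otimes1).
\end{equation}
In general, a map $\xi:\Phi X\to\bar B^*\otimes Y'$ is determined by its \emph{adjunct} $(\ev_{\bar B}\otimes1)(1\otimes\xi)l_{B,X}$.

\emph{Step 2.} The isomorphisms $(1\otimes r_{B,Y})l_{A,B^*\otimes Y}$ are natural in $(A,B)\in\cO$. By the properties of $l$, this reduces to the identity
\[r_{B',Y}\,\Phi(g^\flat\otimes1)=(\bar g^\flat\otimes1)(1\otimes r_{B,Y})\,l_{Z,B^*\otimes Y}\qquad(g:B'\otimes Z\to B).\]
By \eqref{mate} and the definition of $g^\flat$, both sides have adjunct $\Phi\bigl(\ev_B(g\otimes1)\otimes1\bigr)$. Corollary \ref{nat} now gives isomorphisms $J_{X,Y}:\Phi(X\otimes Y)\to\Phi X\otimes\Phi Y$, natural in $X,Y\in\cB$, with
\[(\epsilon_{A,B}\otimes1)J_{A\otimes B^*,Y}=(1\otimes r_{B,Y})\,l_{A,B^*\otimes Y}.\]

\emph{Step 3.} We have
\begin{align*}
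(l_{A,Y}\otimes1)J_{A\otimes Y,Y'}&=(1\otimes J_{Y,Y'})\,l_{A,Y\otimes Y'},\\
(r_{B,Y}\otimes1)J_{B^*\otimes Y,Y'}&=(1\otimes J_{Y,Y'})\,r_{B,Y\otimes Y'}.
\end{align*}
The first identity holds for $Y=A'\otimes B'^*$ by Step 1, and so for all $Y$ by Corollary \ref{nat}. By the first identity and \eqref{mate}, both sides of the second have adjunct $J_{Y,Y'}\Phi(\ev_B\otimes1\otimes1)$. Together they give
\[(J_{X,Y}\otimes1)J_{X\otimes Y,Y'}=(1\otimes J_{Y,Y'})J_{X,Y\otimes Y'}\]
for $X=A\otimes B^*$, and so for all $X$. Thus $(\Phi,J)$ is a tensor functor. The maps $\epsilon_{A,\one}$ identify its restriction to $\cA$ with the given one.

For the second statement, let $\eta$ be a tensor isomorphism on $\cA$. Tensor functors preserve duals, and the maps $\eta_A\otimes(\eta_B^*)^{-1}$ are natural on $\cO$. They extend to an isomorphism $\eta$ on $\cB$. Corollary \ref{nat} gives $\eta_{A\otimes Y}=\eta_A\otimes\eta_Y$. Naturality with respect to $\ev_B\otimes1$ then gives $(\ev\otimes1)(\eta_B\otimes\eta_{B^*\otimes Y})=\ev\otimes\eta_Y$, which forces $\eta_{B^*\otimes Y}=\eta_{B^*}\otimes\eta_Y$. So $\eta_{X\otimes Y}=\eta_X\otimes\eta_Y$ for $X=A\otimes B^*$, and hence for all $X$.
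\end{proof}

By induction on $n$, a tensor equivalence $\cH\to\cH^m$ extends to $\Phi:\cF_{>0}\to\cF_{>m}$, uniquely up to isomorphism. Every tensor functor commutes with $D^2$, by a canonical tensor isomorphism which is compatible with isomorphisms of tensor functors. Hence the functors $D^{-2n}\Phi D^{2n}$ on the subcategories $\cF_{>-2n\ell}$ glue to a tensor autoequivalence of $\cF$, and every extension of $\Phi$ is isomorphic to this one. This proves Proposition \ref{extend}.

\subsection{Proof of Proposition \ref{cuts}}
Let $\Phi_m$ be the extension of $F_mF_0^{-1}$. Then $\Phi_mL_j=L_j^m$ and $\Phi_m\cX_0=\cF_{\le m}$. For $i=i_{m+1}$, let $\sigma_i$ denote the image of $\Phi_m^{-1}\Phi_{m+1}$ in $G$. Tensor equivalences preserve duals and heads, so Proposition \ref{sw} gives
\begin{equation}\label{atom}
\sigma_iL_j=\cS_i(L_j),\qquad\sigma_i\cX_0=\langle\cX_0,L_i\rangle,\qquad w_{\sigma_i}=s_i.
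\end{equation}
Every $i\in I$ occurs among $i_1,\dots,i_\ell$, and $\sigma_i$ does not depend on the occurrence, by Lemma \ref{gen}. The product $\sigma_{i_1}\cdots\sigma_{i_\ell}$ is the image of $\Phi_\ell$, so it takes $\cX_0$ to $D\cX_0$.

\begin{lem}\label{stab}
The stabilizer of $\cX_0$ in $G$ is $\Aut\Delta$, acting by $pL_j=L_{p(j)}$.
\end{lem}
\begin{proof}
An element of the stabilizer preserves $\cF_{>0}$ by Lemma \ref{commutant}. So it preserves $\cH=\cF_{>0}\cap D\cX_0$. The $L_j$ are the nontrivial simple objects of $\cH$ which are not constituents of a product of two nontrivial simple objects of $\cH$. Also, $i\sim j$ if and only if $L_i$ and $L_j$ do not commute. Hence the $L_j$ are permuted by an automorphism of $\Delta$. This permutation determines the element, by Lemma \ref{gen}. Every automorphism occurs, by Proposition \ref{extend}.
\end{proof}

Let $i\sim j$. The simple module $\sigma_i\sigma_jL_i$ is the head of $\hd(L_i\otimes L_j)\otimes L_i^*$. In $\cR$ one sees that $\hd(L_i\otimes L_j)$ embeds in $L_j\otimes L_i$. So $\sigma_i\sigma_jL_i=L_j$, by \eqref{adj}. From \eqref{atom} we get
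\begin{equation}\label{join}
\langle\cX_0,L_i,L_j\rangle=\begin{cases}\sigma_i\sigma_j\sigma_i\cX_0,&i\sim j,\\ \sigma_i\sigma_j\cX_0,&i\not\sim j,\ i\ne j.\end{cases}
\end{equation}
The left side is symmetric in $i$ and $j$. So the two sides of each braid relation differ by an element of $\Aut\Delta$. This element acts trivially on $Q$, and hence is the identity. Lemma \ref{gen} also gives $p\sigma_ip^{-1}=\sigma_{p(i)}$. We obtain a homomorphism $\Br\rtimes\Aut\Delta\to G$. Moreover $\delta^N\cX_0=D^N\cX_0$, and $a\preceq b$ implies $a\cX_0\subseteq b\cX_0$.

\begin{lem}\label{faithful}
If $a\cX_0\subseteq b\cX_0$, then $a\preceq b$.
\end{lem}
\begin{proof}
We first show that if $b\in\Br^+$ and $L_i\in b\cX_0$, then $\sigma_i\preceq b$. We use induction on the length of $b$, for all $i$ at once. Since $L_i\notin\cX_0$, we can write $b=\sigma_jb'$ with $b'\in\Br^+$, and we may assume $j\ne i$. Then $b\cX_0\supseteq\langle\cX_0,L_i,L_j\rangle$.

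If $i\not\sim j$, then \eqref{join} gives $b'\cX_0\supseteq\sigma_i\cX_0$. So $\sigma_i\preceq b'$, and $\sigma_i\sigma_j=\sigma_j\sigma_i\preceq b$. If $i\sim j$, it gives $b'\cX_0\supseteq\sigma_i\sigma_j\cX_0$. Applying the inductive hypothesis twice, we get $\sigma_i\sigma_j\preceq b'$. So $\sigma_i\sigma_j\sigma_i=\sigma_j\sigma_i\sigma_j\preceq b$.

To prove the lemma, multiply by a power of $\delta$ to make $a$ and $b$ positive. If $a=\sigma_ia'$ with $a'$ positive, then $L_i\in b\cX_0$, so $b=\sigma_ib'$ with $b'$ positive. Cancel $\sigma_i$ and use induction on the length of $a$.
\end{proof}

\begin{lem}\label{grow}
A cut $\cX$ which properly contains $\cX_0$ contains some $L_i$.
\end{lem}
\begin{proof}
Take a simple object of $\cX$ which is not in $\cX_0$. Applying a power of $D^{-1}$, we find $V(\bpi\bpi')\in\cX$ with $1\ne\bpi\in\mathcal P_{(0,\ell]}$ and $\bpi'\in\mathcal P_{\le0}$. By \eqref{order} and \eqref{adj}, $V(\bpi)$ embeds in $V(\bpi\bpi')\otimes D^{-1}V(\bpi')$. So $V(\bpi)\in\cX$. Next, $V(\bpi)$ is a quotient of $L_i\otimes M$ for some $i$ and some $M\in\cH$. Thus $L_i$ embeds in $V(\bpi)\otimes D^{-1}M$, and $D^{-1}M\in\cX_0$.
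\end{proof}

Let $\cX$ be a cut, with $\delta^{-N}\cX_0\subseteq\cX\subseteq\delta^N\cX_0$. By Lemma \ref{faithful}, the set of $b\succeq\delta^{-N}$ with $b\cX_0\subseteq\cX$ is finite. Let $b$ be a maximal element. If $b\cX_0\ne\cX$, then $b^{-1}\cX$ contains some $L_i$ by Lemma \ref{grow}. This gives $b\sigma_i\cX_0\subseteq\cX$, a contradiction. So $\cX=b\cX_0$, and $\Br$ acts simply transitively on the set of cuts. Since $G$ acts on the same set with stabilizer $\Aut\Delta$, we conclude that $G=\Br\rtimes\Aut\Delta$.

\subsection{Proof of Proposition \ref{split}}
We single out lifts of the $\sigma_i$ by their effect on $R$--matrices. From now on $d_{ij}$ is the order of the pole of $R^{\rm norm}_{L_i,L_j}$ at $z=1$. By Proposition \ref{dfacts}(i), these numbers define an orientation of $\Delta$. Define a bilinear form on $Q$ by $\chi(\alpha_i,\alpha_j)=\delta_{ij}-d_{ij}$, so that $\chi(\alpha,\beta)+\chi(\beta,\alpha)=(\alpha,\beta)$.

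Let $\gamma:Q\times Q\to\mathcal G$ be the bicharacter with $\gamma(\alpha_i,\alpha_j)R_{L_i,L_j}=R^{\rm norm}_{L_i,L_j}$. For modules $M,N$ which each lie in a block, put
\[\rho_{M,N}=\gamma(\wt M,\wt N)\,R_{M,N}.\]
This family is natural and multiplicative. Naturality with respect to evaluation maps shows that $\rho_{M^*,N}^{-1}$ and $\rho_{M,N^*}^{-1}$ are partial transposes of $\rho_{M,N}$, and that $\rho_{M^*,N^*}$ is its transpose. So rationality and the identity $\rho_{N,M}(z^{-1})\rho_{M,N}(z)=1$ pass from the $L_i$ to duals, tensor products and quotients. By Lemma \ref{gen} they hold for all simple $M,N$.

We have $\Deg\gamma(\alpha_i,\alpha_j)=\Lambda(L_i,L_j)-2d_{ij}=d_{ji}-d_{ij}$. Hence, for simple $M,N$ of weights $\alpha,\beta$, the order of the pole of $\rho_{M,N}$ at $z=1$ is
\begin{equation}\label{pole}
d(M,N)=\tfrac12\bigl(\Lambda(M,N)+(\alpha,\beta)\bigr)-\chi(\alpha,\beta).
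\end{equation}
A negative value means a zero.

Let $\mathsf A$ be $\bk[[x]]$ or $\bk[[u,v]]$, with maximal ideal $\mathfrak m$. Consider the $U\otimes\mathsf A$--modules $X$ which are finitely generated over $\mathsf A$ and have $X/\mathfrak mX\in\cF$. A tensor autoequivalence acts $\mathsf A$--linearly on these, by $\Phi X=\varprojlim\Phi(X/\mathfrak m^nX)$. It commutes with $\otimes_{\mathsf A}$, with completed tensor products over $\bk$, and with setting $u=v$, because these are built from tensor products and cokernels in $\cF$.

Give $\widehat M$ the variable $u$ and $\widehat N$ the variable $v$, and put $z=(1+v)/(1+u)$. For simple $M,N$, the $\bk[[u,v]]$--linear intertwiners $\widehat M\mathbin{\hat\otimes}\widehat N\to\widehat N\mathbin{\hat\otimes}\widehat M$ form a module of rank one. It is freely generated by $(u-v)^{d(M,N)}\rho_{M,N}$, since this matrix has a unit among its entries.

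\begin{lem}\label{theta}
Let $\Aut'\cF$ be the set of $\Phi$ such that $\Phi\widehat{L_i}\cong\widehat{\Phi L_i}$ over $\bk[[x]]$ for all $i$.
\begin{enumerate}
\item[(i)] If $\Phi\in\Aut'\cF$, then $\Phi\widehat M\cong\widehat{\Phi M}$ for every simple $M$. In particular, $\Aut'\cF$ is a group.
\item[(ii)] For such $\Phi$ there is a bicharacter $\theta_\Phi$ of $Q$, with values in $(\operatorname{Frac}\bk[[u,v]])^\times$, such that
\[\Phi(\rho_{M,N})=\theta_\Phi(\wt M,\wt N)\,\rho_{\Phi M,\Phi N}\]
for all simple $M,N$. It satisfies $\theta_\Phi(\alpha,\beta)(u,v)\,\theta_\Phi(\beta,\alpha)(v,u)=1$ and
\[\theta_{\Phi\Psi}(\alpha,\beta)=\theta_\Psi(\alpha,\beta)\,\theta_\Phi(w_\Psi\alpha,w_\Psi\beta).\]
\item[(iii)] The map $\Phi\mapsto(\theta_\Phi(\alpha_i,\alpha_j))$ is an isomorphism $\Aut'\cF\cap\Aut_0\cF\to\Theta$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The functor $M\mapsto\widehat M$ is a tensor functor, so the property passes to duals. Suppose it holds for $M_1$ and $M_2$, and that $M=\hd(M_1\otimes M_2)$ is simple and occurs once. Then $\Phi\widehat M$ is a quotient of $\widehat X$, where $X=\Phi M_1\otimes\Phi M_2$. Let $K$ be the kernel of $X\to\Phi M$. No constituent of $\widehat K/x^n$ is isomorphic to $\Phi M$, while all $n$ constituents of $\Phi\widehat M/x^n$ are. So the quotient map factors through $\widehat{\Phi M}$. The induced map is an isomorphism, by comparing lengths modulo $x^n$. Now use Lemma \ref{gen}.

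(ii) The displayed equation defines a scalar $\theta(M,N)$. It does not depend on the isomorphisms chosen in (i), because the automorphisms of $\widehat M$ are scalars. Since $\rho$ is natural and multiplicative, $\theta$ is inverted by $D^{\pm1}$ and is multiplicative for heads, in each argument. By Lemma \ref{gen} it is the bicharacter determined by its values on the $L_i$. The two identities follow from the definition.

(iii) In the notation of Lemma \ref{kernel}, the intersection consists of the elements with $\varphi=1$. Under $F_0$, the elements $t_1e(i,j)$ become scalar multiples of the intertwiners $\rho$ between the $L_i$. So $\theta_\Phi$ records exactly the factors by which these elements are rescaled.
\end{proof}

For a real simple $M$, the map $R^{\rm norm}_{M,M}$ is the identity at $z=1$, because $M\otimes M$ is simple. Hence $\rho_{M,M}$ is a sign $\kappa(M)$ at $z=1$. We have $\kappa(L_i)=1$, and $\kappa(L_i^*)=1$ by transposition. An element $\Phi\in\Aut'\cF$ preserves generators of the modules of intertwiners, and it preserves scalar maps. So for simple $M,N$ of weights $\alpha,\beta$,
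\begin{equation}\label{values}
\begin{gathered}
\theta_\Phi(\alpha,\beta)\in(u-v)^{d(\Phi M,\Phi N)-d(M,N)}\,\bk[[u,v]]^\times,\\
\theta_\Phi(\alpha,\alpha)|_{u=v}=\kappa(M)\,\kappa(\Phi M)\quad\text{if $M$ is real}.
\end{gathered}
\end{equation}

\begin{lem}\label{sign}
If $i\sim j$, then $\kappa(\hd(L_i\otimes L_j))=(-1)^{d_{ij}}$.
\end{lem}
\begin{proof}
Name the two vertices so that $d_{ij}=0$. Then $M=\hd(L_i\otimes L_j)$ is the image of $R^{\rm norm}_{L_i,L_j}$ at $z=1$, so it contains the highest weight. By multiplicativity $\rho_{M,M}=R^{\rm norm}_{M,M}$, and $\kappa(M)=1$.

The category $\langle L_i,L_j\rangle$ is the category $\cR$ of type $A_2$. So it has a tensor autoequivalence $\Xi$ which exchanges $\widehat{L_i}$ and $\widehat{L_j}$. The proofs of Lemma \ref{theta}(i),(ii) and of \eqref{values} apply to $\Xi$ within this category. They show that $\theta_\Xi(\alpha_i,\alpha_j)$ has odd order along $u=v$, while $\theta_\Xi(\alpha_i,\alpha_i)$ and $\theta_\Xi(\alpha_j,\alpha_j)$ equal $1$ there. Hence $\theta_\Xi(\alpha_i+\alpha_j,\alpha_i+\alpha_j)=-1$ at $u=v$. Thus $\Xi M=\hd(L_j\otimes L_i)$ has sign $-1$.
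\end{proof}

For an integral bilinear form $c$ on $Q$, put
\[\theta^c(\alpha,\beta)=(u-v)^{c(\alpha,\beta)}(v-u)^{-c(\beta,\alpha)}.\]
Let $h_i=(\alpha_i,-)$ and $g_i=\chi(\alpha_i,-)$, and let $c_i=h_i\otimes g_i$.

\begin{lem}\label{lift}
The element $\sigma_i$ has a lift $T_i\in\Aut'\cF$ with $\theta_{T_i}=\theta^{c_i}$.
\end{lem}
\begin{proof}
The functors $\Phi_m$ lie in $\Aut'\cF$ by Proposition \ref{sw}, so $\sigma_i$ has some lift $T\in\Aut'\cF$. The family $(TL_j)=\cS_i\cD^0$ is a complete duality datum, so $\Lambda(TL_j,TL_k)=\Lambda(L_j,L_k)$. Let $\alpha,\beta$ be simple roots. By \eqref{pole} and \eqref{values}, $\theta_T(\alpha,\beta)$ is a unit times the power of $u-v$ with exponent
\[\chi(\alpha,\beta)-\chi(s_i\alpha,s_i\beta)=c_i(\alpha,\beta)-c_i(\beta,\alpha).\]
The number $c_i(\alpha_j,\alpha_j)$ is $2$ for $j=i$, and is $d_{ij}$ otherwise. By Lemma \ref{sign} and \eqref{values}, $\theta_T(\alpha_j,\alpha_j)$ and $\theta^{c_i}(\alpha_j,\alpha_j)$ agree at $u=v$. Thus $\theta^{c_i}/\theta_T$ is an element of $\Theta$. By Lemma \ref{theta}(iii) it equals $\theta_\Psi$ for some $\Psi\in\Aut'\cF\cap\Aut_0\cF$. Take $T_i=T\Psi$.
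\end{proof}

By Lemma \ref{theta}, an element of $\Aut'\cF$ is determined by its image in $G$ together with its bicharacter. The braid relations hold in $G$, so it remains to compare bicharacters.

If $i\not\sim j$ and $i\ne j$, then $s_j$ fixes $h_i$ and $g_i$. So $T_iT_j$ and $T_jT_i$ both have bicharacter $\theta^{c_i+c_j}$. If $i\sim j$, then
\[h_js_i=h_i+h_j,\quad g_js_i=g_j+d_{ji}h_i,\quad h_is_js_i=h_j,\quad g_is_js_i=g_i-d_{ji}h_i+d_{ij}h_j.\]
So $T_iT_jT_i$ has bicharacter $\theta^c$, where
\begin{align*}
c&=h_i\otimes g_i+h_js_i\otimes g_js_i+h_is_js_i\otimes g_is_js_i\\
&=(h_i+h_j)\otimes(g_i+g_j)+d_{ji}\,h_i\otimes h_i+d_{ij}\,h_j\otimes h_j.
\end{align*}
This expression is symmetric in $i$ and $j$. Proposition \ref{split} follows, and Theorem \ref{main} is proved.

\subsection{Blocks, duality data and root modules}
Since $w_{\sigma_i}=s_i$, the theorem answers the question with which we began.

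\begin{cor}
A tensor autoequivalence carrying $\cF_\beta$ to $\cF_\gamma$ exists if and only if $\gamma\in(\mathcal W\rtimes\Aut\Delta)\beta$. In particular, blocks in one Weyl group orbit are equivalent abelian categories.
\end{cor}

\begin{cor}
The group $\Br\rtimes\Aut\Delta$ acts simply transitively on the complete duality data. Every complete duality datum is obtained from $\cD^0$ by the operations $\cS_i^{\pm1}$ and a relabelling.
\end{cor}
\begin{proof}
We have $b\sigma_i\cD^0=\cS_i(b\cD^0)$. So the orbit of $\cD^0$ consists of complete duality data which are obtained in the stated way. The stabilizer is trivial by Lemma \ref{gen}.

Let $(M_i)$ be any complete duality datum, and put $\cX=\langle D^kM_i:k<0,\ i\in I\rangle$. By completeness all the $L_j$ lie in some $D^N\cX$. So $\cX$ is a cut, say $\cX=b\cX_0$. Each $M_i$ lies in $D\cX$, and commutes with the simple objects of $D^{-1}\cX$ by Proposition \ref{dfacts}(iii),(iv). By Lemma \ref{commutant}, $b^{-1}M_i\in\cH$.

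The weights of these modules are sums of simple roots. By Proposition \ref{dfacts}(ii), their Gram matrix is the Cartan matrix of $\Delta$. They therefore form a base of the root system which consists of positive roots, so they are the simple roots. The only simple object of $\cH$ of weight $\alpha_j$ is $L_j$. Hence $M_i=bL_{p(i)}$ for some $p\in\Aut\Delta$.
\end{proof}

\begin{cor}
The root modules form a single orbit of $\Br$. In particular, any two fundamental modules in $\cF$ are related by a tensor autoequivalence.
\end{cor}
\begin{proof}
The modules $bL_i$ belong to complete duality data, so they are root modules. They form one orbit, because $\sigma_i\sigma_jL_i=L_j$ for $i\sim j$. This orbit is stable under $D^{\pm1}$ and contains $S_1,\dots,S_\ell$, so it contains every $S_k$.

Let $L$ be a root module, and choose $N$ with $L\in\cF_{>-N\ell}$. The subcategory $\langle D^{-N}\cX_0,\ D^kL:k<0\rangle$ is a cut, say $b\cX_0$. As in the previous proof, $M=b^{-1}L$ lies in $\cH$. Moreover $M\otimes M^*$ has length two. We show that every simple $M\in\cH$ with this last property lies in the orbit, by induction on the height of $\wt M$.

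Choose $i$ with $(\wt M,\alpha_i)>0$. If $\sigma_i^{-1}M$ or $\sigma_iM$ lies in $\cH$, we are done by induction. Otherwise let $i=i_{m+1}$. Then $\Phi_mM$ lies in $\cH^m$ but not in $\cH^{m+1}$, so its Drinfeld polynomial is divisible by $S_{m+1}=\Phi_mL_i$. Likewise, the Drinfeld polynomial of $\Phi_{m+1}M$ is divisible by $S_{m+1+\ell}=\Phi_{m+1}L_i$. By \eqref{order}, there are simple $X,Y\in\cH$ such that $M$ is a quotient of $Y\otimes L_i$ and a submodule of $X\otimes L_i$.

Since $L_i$ is simple, the resulting composite
\[M\otimes M^*\longrightarrow X\otimes L_i\otimes M^*\longrightarrow X\otimes Y^*\]
is nonzero \cite[Section 3]{KKKO}. By \eqref{order}, the target has simple socle $V(\bpi_X\bpi_Y^*)$, where $\bpi_X$ denotes the Drinfeld polynomial of $X$. This socle must be one of the two constituents $\one$ and $V(\bpi_M\bpi_M^*)$ of the source. Since $X\not\cong M$, it is $\one$. So $X=\one$ and $M=L_i$.
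\end{proof}

\end{document}
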